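\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\integers}{{\mathbb Z}}
\newcommand{\expect}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Young's Inequality and Marton's Conjecture]{Quasi--Extremizers of Young's Inequality and the Optimal Form of Marton's Conjecture}
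\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set with doubling constant $K$ in an Abelian group of exponent $m$ is covered by $(2K)^{O(\log m)}$ cosets of a subgroup no larger than the set. The order $\log m$ is optimal, as it is in the resulting inverse theorem for Young's convolution inequality. Both follow from a polynomial Freiman--Ruzsa theorem which holds, with one absolute constant, for all modules over all rings.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact Abelian group, equipped with a Haar measure. If $p_1,p_2,p_3\in(1,\infty)$ and $\sum_j p_j^{-1}=2$, then Young's inequality gives
\begin{equation}\label{young}
|\langle f_1*f_2,f_3\rangle|\le \prod_{j=1}^3\norm{f_j}_{p_j}.
\end{equation}
Triples which come close to the optimal constant are understood. For $\reals^d$ they are close to Gaussians, by a theorem of Christ \cite{christyoung}. When the optimal constant is $1$, they are close in modulus to multiples of indicator functions of cosets of compact open subgroups \cite{fournier},\cite{eisnertao}.

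This paper concerns quasi-extremizers, for which the two sides of \eqref{young} have ratio at least $\delta$, with $\delta$ arbitrarily small. Such triples already arise in the stability theory of the Hausdorff--Young inequality \cite{christHY}. For groups of finite exponent we obtain bounds of the correct order in both $\delta$ and the exponent.

\begin{theorem}\label{thm:young}
For each such $(p_1,p_2,p_3)$ there exists $C<\infty$ with the following property. Let $m\ge2$, and let $G$ be a locally compact Abelian group with $mG=0$. If $0<\delta\le\frac12$ and the nonzero functions $f_j\in L^{p_j}(G)$ satisfy $|\langle f_1*f_2,f_3\rangle|\ge\delta\prod_j\norm{f_j}_{p_j}$, then there exist a compact open subgroup $V$ and points $x_1,x_2$ and $x_3=x_1+x_2$ such that
\begin{equation}\label{youngconclusion}
\int_{x_j+V}|f_j|\ \ge\ \delta^{C\log m}\,|V|^{1-1/p_j}\norm{f_j}_{p_j}\qquad\text{for } j=1,2,3.
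\end{equation}
\end{theorem}

The underlying statement about sets is Marton's conjecture, also called the polynomial Freiman--Ruzsa conjecture for bounded torsion.

\begin{theorem}\label{thm:marton}
There is an absolute constant $C$ with the following property. Let $G$ be an Abelian group with $mG=0$, $m\ge2$, and let $A\subset G$ be a finite nonempty set with $|A+A|\le K|A|$.
\begin{enumerate}
\item $A$ is covered by $(2K)^{C\log m}$ cosets of a subgroup $V$ with $|V|\le|A|$.
\item Let $\ell=\log_2(2m)$. For every $\eta\in(0,1]$, $A$ is covered by $K^{C/\eta}$ cosets of a subgroup $V$ with $|V|\le K^{C\ell^{1+\eta}}|A|$.
\end{enumerate}
\end{theorem}

Marton's conjecture was proved by Gowers, Green, Manners and Tao \cite{GGMT1},\cite{GGMT2}, with exponent $O(m^3)$ in (1). To our knowledge this has remained the best exponent that is independent of $K$. The order $\log m$ cannot be lowered in either theorem; see Proposition~\ref{prop:sharp}. In (2) the number of cosets does not depend on $m$. The choice $\eta=1/\log_2\ell$ gives $K^{O(\log\ell)}$ cosets of a subgroup of size $K^{O(\log m)}|A|$.

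Our main result is a more general theorem, in which torsion plays no part. Write $\lambda\cdot A=\{\lambda a:a\in A\}$.

\begin{theorem}\label{thm:module}
There is an absolute constant $C$ with the following property. Let $G$ be any module over any ring $R$ with identity. If a finite nonempty set $A\subset G$ satisfies
\begin{equation}\label{dilatehyp}
|A+\lambda\cdot A|\le K|A|\qquad\text{for every }\lambda\in R,
\end{equation}
then $A$ is covered by $K^C$ cosets of a submodule $V$ with $|V|\le K^C|A|$.
\end{theorem}

Conversely, the conclusion implies \eqref{dilatehyp} with $K^{3C}$ in place of $K$. For $R=\integers$ the theorem therefore characterizes, up to an absolute power and in all Abelian groups at once, the sets which are commensurate with subgroups. Theorem~\ref{thm:marton} uses the entropy form of this result. The factor $\log m$ is the number of binary digits of a residue modulo $m$.

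We do not settle the corresponding problem for $\integers$ or $\reals^d$ under the sole hypothesis $|A+A|\le K|A|$. There subgroups must be replaced by convex progressions \cite{lovettregev}, and Raghavan \cite{raghavan} has obtained bounds of the form $K^{O(\log\log K)}$. A different theorem with a hypothesis on dilates, for function fields, is due to Bloom \cite{bloom}. Our absolute constants are effective but very large.

The proof follows the entropy decrement strategy of \cite{GGMT1},\cite{GGMT2}. From those papers come the use of sums and fibres, the near independence of the row and column sums of an array, and the concluding Balog--Szemer\'edi--Gowers step. As is explained in \cite{GGMT1}, that strategy is obstructed by Gaussians, whose doubling is reduced by neither sums nor fibres. When $m$ is large, $(\integers/m\integers)^n$ carries good approximations to Gaussians.

We remove this obstruction by applying an independent random invertible scalar to every copy of the random variable. Random multipliers have been used for a related purpose in polar coding \cite{STA}. After this randomization, no linear form in $N$ copies has substantially more entropy than their sum, whatever its coefficients may be. On the other hand, if sums and fibres give no decrement, then $\log_2 N$ partial sums of these copies behave like independent variables once the total is fixed. These two facts together produce a decrement whose size does not depend on the group.

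Throughout the paper $C$ denotes a finite constant whose value may change between occurrences. It is absolute, except that in connection with Theorem~\ref{thm:young} it may depend on the $p_j$. All random variables take finitely many values. Entropy and mutual information are denoted by $\bH$ and $\bI$, and $U_A$ is uniformly distributed on $A$.

\section{Invariant ensembles}

We begin with standard facts, for which see \cite{tao} and the appendix of \cite{GGMT1}. If $X,Y,Z$ are independent then
\begin{equation}\label{KV}
0\le \bH(X+Y+Z)-\bH(Y+Z)\le \bH(X+Y)-\bH(Y)=\bI(X;X+Y).
\end{equation}
If $X,Z_1,\dots,Z_n$ are independent and $\phi_i$ are arbitrary maps, then subadditivity of entropy gives
\begin{equation}\label{parallel}
\bI\big(X;(\phi_i(X)+Z_i)_{i\le n}\big)\le\sum_i\big[\bH(\phi_i(X)+Z_i)-\bH(Z_i)\big].
\end{equation}
The Ruzsa distance between probability measures $\mu,\nu$ is
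\[ d[\mu;\nu]=\bH(X-Y)-\tfrac12\bH(X)-\tfrac12\bH(Y),\]
where $X,Y$ are independent with laws $\mu,\nu$. We also write $d[X;Y]$. It is nonnegative and symmetric, and satisfies the triangle inequality. It vanishes only when $\mu,\nu$ are uniform on cosets of one and the same finite subgroup.

In \S\S2--4, $G$ is a finite Abelian group and $\Gamma$ is a group of automorphisms of $G$ such that
\begin{equation}\label{hyp}
\begin{gathered}
-1\in\Gamma,\text{ and every finite sum of elements of $\Gamma$}\\
\text{is a sum of exactly four elements of $\Gamma$.}
\end{gathered}
\end{equation}
Sums are taken in the ring of endomorphisms of $G$. We call them \emph{scalars}; zero is a scalar.

\begin{definition}
An \emph{ensemble} $\cY$ is a finitely supported probability distribution on the set of probability measures on $G$. It is \emph{invariant} if it is preserved by each map $\mu\mapsto\gamma\mu$, $\gamma\in\Gamma$, where $\gamma\mu$ is the image of $\mu$ under $\gamma$. A \emph{copy} $Y$ of $\cY$ is produced by drawing a measure $\mu$ from $\cY$, and then drawing $Y$ from $\mu$. We call $\mu$ the \emph{label} of $Y$.
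\end{definition}

Independent copies have independent labels. \emph{Every entropy and mutual information involving copies of ensembles is conditioned on all labels.} The inequalities above hold for each value of the labels, and hence persist under this convention.

Define $\bd(\cY,\cZ)=\expect\, d[\mu;\nu]$, with $\mu,\nu$ drawn independently from $\cY,\cZ$. This satisfies the triangle inequality. A single measure $\nu$ is regarded as an ensemble. Its \emph{orbit} $\Gamma\nu$ is the law of $\gamma\nu$ for uniformly random $\gamma\in\Gamma$. Orbits are invariant, and if $\cY$ is invariant then
\begin{equation}\label{orbit}
\bd(\Gamma\nu,\Gamma\nu)=\expect_\gamma\, d[\nu;\gamma\nu],\qquad \bd(\cY,\Gamma\nu)=\bd(\cY,\nu).
\end{equation}

Let $\cY$ be invariant, with independent copies $Y_1,Y_2,\dots$. Write
\[ h(n)=\bH(Y_1+\dots+Y_n),\qquad k=\bd(\cY,\cY)=h(2)-h(1).\]
The last equality holds because $-1\in\Gamma$. By \eqref{KV}, $0\le h(n+1)-h(n)\le k$.

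The conditional law of $Y_1+\dots+Y_n$, given the labels, is a random measure. It thus defines an ensemble $\cY^{*n}$. Likewise the conditional law of $Y_j$, given the labels and $Y_1+\dots+Y_j$, defines the \emph{fibre} $\cF_j$ for $j\ge2$. These constructions commute with automorphisms, so both ensembles are invariant. A copy of $\cF_j$ has entropy
\begin{equation}\label{fibreentropy}
h(1)+h(j-1)-h(j)\ \ge\ h(1)-k.
\end{equation}

The next lemma is the reason for introducing ensembles.

\begin{lemma}\label{lemma:forms}
For arbitrary scalars $c_1,\dots,c_n$,
\[ \bH\Big(\sum_{i=1}^n c_iY_i\Big)\le h(4n)+4\big[h(2n)-h(n)\big].\]
\end{lemma}

\begin{proof}
Write $c_i=\sum_{l=1}^4\gamma_{il}$ with $\gamma_{il}\in\Gamma$, and set $L_l=\sum_i\gamma_{il}Y_i$. Let $Z_1,\dots,Z_4$ be independent copies of $\cY^{*n}$, independent of the $Y_i$. For fixed $l$ the variables $\gamma_{il}Y_i$ are independent copies of $\cY$, so $\bH(L_l+Z_l)=h(2n)$. With $L=\sum_lL_l$ and $Z=\sum_lZ_l$, data processing and \eqref{parallel} give
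\[ \bH(L+Z)-h(4n)=\bI\big((Y_i)_i;L+Z\big)\le 4\big[h(2n)-h(n)\big].\]
Finally, $\bH(L)\le\bH(L+Z)$.
\end{proof}

\begin{lemma}\label{lemma:nearby}
Let $N\ge5$ and $n\le N$. Let $L=\sum_{i\le n}c_iY_i$, where the scalars $c_i$ are either fixed, or are chosen independently of the copies and counted among the labels. Let $\cZ$ be the ensemble of conditional laws of $L$, given the labels and any further random variable. If a copy of $\cZ$ has entropy at least $h(1)-3k$, then $\bd(\cY,\cZ)\le10Nk$.
\end{lemma}

\begin{proof}
For independent copies $Y,Z$ of $\cY,\cZ$,
\[ \bd(\cY,\cZ)=\big[\bH(Y+Z)-h(1)\big]+\tfrac12\big[h(1)-\bH(Z)\big].\]
Conditioning does not increase entropy. So Lemma~\ref{lemma:forms}, applied to $n+1$ copies, bounds the first bracket by $8(n+1)k$. The second term is at most $\frac32k$.
\end{proof}

Our goal in the next two sections is the following decrement.

\begin{proposition}\label{prop:decrement}
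There exist absolute constants $\eps>0$ and $B<\infty$ such that whenever \eqref{hyp} holds, for every invariant ensemble $\cY$ there exists an invariant ensemble $\cZ$ satisfying
\[ \bd(\cZ,\cZ)\le(1-\eps)\,\bd(\cY,\cY),\qquad \bd(\cY,\cZ)\le B\,\bd(\cY,\cY).\]
\end{proposition}

Fix the constants
\[ t=2^{20},\qquad N=2^t,\qquad w=2^{t/2},\qquad B=200N,\qquad \eps=(200tN)^{-1}.\]
If $k=0$, take $\cZ=\cY$. Assume therefore that $k>0$ and that the proposition fails for $\cY$, so that
\begin{equation}\label{nodecrement}
\bd(\cZ,\cZ)>(1-\eps)k\quad\text{for all invariant $\cZ$ with }\bd(\cY,\cZ)\le Bk.
\end{equation}

\section{Control of row and column sums}

For an invariant ensemble $\cZ$ with independent copies $Z_i$, put
\[\Delta_a(\cZ)=\bH(Z_1+\dots+Z_a)-\bH(Z_1).\]
Consider an array $(Y_{ij})_{i\le a,\,j\le b}$ of independent copies of $\cY$. Let $\sR=(\sR_i)_{i\le a}$ be its row sums, $\sC=(\sC_j)_{j\le b}$ its column sums, and $S$ its total. The following is a version of the multidistance chain rule of \cite{GGMT2}.

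\begin{lemma}\label{lemma:chain}
$\displaystyle \bI(\sR;\sC\,|\,S)\le b\,\Delta_a(\cY)-\Delta_a(\cY^{*b})-\sum_{j=2}^b\Delta_a(\cF_j).$
\end{lemma}

\begin{proof}
Each of $\sR,\sC$ determines $S$, so
\[ \bI(\sR;\sC\,|\,S)=\bH(\sC\,|\,S)-\bH(\sC\,|\,\sR)=b\,h(a)-h(ab)-\bH(\sC\,|\,\sR).\]
Let $\Sigma_j=(Y_{i1}+\dots+Y_{ij})_{i\le a}$. Both $\sR$ and $\sC_{j+1},\dots,\sC_b$ are determined by $\Sigma_j$ together with the columns of index greater than $j$. Those columns are independent of the first $j$ columns. Therefore
\[ \bH(\sC\,|\,\sR)\ge\sum_{j=2}^b\bH(\sC_j\,|\,\sC_{j+1},\dots,\sC_b,\sR)\ge\sum_{j=2}^b\bH(\sC_j\,|\,\Sigma_j).\]
When $\Sigma_j$ is adjoined to the labels, $Y_{1j},\dots,Y_{aj}$ become independent copies of $\cF_j$. By \eqref{fibreentropy}, the last sum thus equals $\sum_j\Delta_a(\cF_j)+b\,h(1)-h(b)$. Substituting this gives the lemma.
\end{proof}

\begin{lemma}\label{lemma:independent}
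Assume \eqref{nodecrement}. Then
\begin{equation}\label{growth}
h(2b)-h(b)\le1.01\,k\qquad\text{for all } b\le2N,
\end{equation}
and the $w\times w$ array satisfies
\begin{equation}\label{rowscolumns}
\bI(\sR;\sC\,|\,S)\le k/200.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:nearby} and \eqref{fibreentropy}, the bound \eqref{nodecrement} applies to $\cY^{*n}$ and to $\cF_j^{*n}$, for all $n\le N$ and $j\ge2$. Take $a=2$ in Lemma~\ref{lemma:chain}. The left-hand side is nonnegative, so
\begin{equation}\label{finegrowth}
h(2b)-h(b)\le bk-(b-1)(1-\eps)k\le(1+b\eps)k.
\end{equation}
This implies \eqref{growth}.

For any invariant $\cZ$ we have the telescoping identity
\[ \Delta_w(\cZ)=\sum_{l=0}^{t/2-1}\bd\big(\cZ^{*2^l},\cZ^{*2^l}\big).\]
Hence $\Delta_w(\cY)\le\frac t2(1+w\eps)k$ by \eqref{finegrowth}. Since $w^2=N$, \eqref{nodecrement} shows that $\Delta_w(\cY^{*w})$ and each $\Delta_w(\cF_j)$ are at least $\frac t2(1-\eps)k$. Lemma~\ref{lemma:chain} with $a=b=w$ now gives
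\[ \bI(\sR;\sC\,|\,S)\le \tfrac t2\,w(w+1)\eps k\le tN\eps k=k/200.\qedhere\]
\end{proof}

\section{Combinations of half sums}

We need a variant of the entropic Balog--Szemer\'edi--Gowers lemma \cite{tao},\cite{GGMT1} in which a single conditioning serves for every automorphism.

\begin{lemma}\label{lemma:bsg}
Let $P,Q$ be jointly distributed $G$--valued random variables, and let $\nu_y$ be the law of $P$ given $Q=y$. For every automorphism $\gamma$,
\[ \expect\, d[\nu_Q;\gamma\nu_Q]\le\bH(P+\gamma Q)+\bH(P+Q)-\bH(P)-\bH(Q)+3\,\bI(P;Q).\]
\end{lemma}

\begin{proof}
Given $Q$, let $P_1,P_2$ be independent with law $\nu_Q$. The variable
\[ P_1-\gamma P_2=(P_1+\gamma Q)-\gamma(P_2+Q)\]
is a function of the pair $(P_1,P_2)$, and also of the pair $(P_1+\gamma Q,P_2+Q)$. The two pairs together determine $(P_1,P_2,Q)$. By submodularity and subadditivity,
\[ \bH(P_1-\gamma P_2)+\bH(P_1,P_2,Q)\le2\bH(P)+\bH(P+\gamma Q)+\bH(P+Q).\]
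Here $\bH(P_1,P_2,Q)=\bH(Q)+2\bH(P)-2\,\bI(P;Q)$. The lemma follows, because
\begin{align*}
\expect\, d[\nu_Q;\gamma\nu_Q]&=\bH(P_1-\gamma P_2\,|\,Q)-\bH(P\,|\,Q)\\
&\le\bH(P_1-\gamma P_2)-\bH(P)+\bI(P;Q).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decrement}]
Continue to assume \eqref{nodecrement}. Index $N$ independent copies $Y_v$ of $\cY$ by $v\in\{0,1\}^t$, and form the total and the half sums
\[ S=\sum_vY_v,\qquad T_i=\sum_{v:\,v_i=1}Y_v\quad(1\le i\le t).\]
Let $\gamma_1,\dots,\gamma_t$ be independent uniform elements of $\Gamma$, independent of everything else, and count them among the labels. Define
\[ g(u)=\bH\Big(\sum_{i=1}^u\gamma_iT_i\ \Big|\ S\Big).\]
Permuting the coordinates of the cube shows that any other set of $u$ indices gives the same value.

Firstly, $g$ has bounded total increase. Since $T_1$ and $S-T_1$ are independent, \eqref{growth} gives
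\begin{equation}\label{gone}
g(1)=2h(N/2)-h(N)\ge h(N)-2.02\,k.
\end{equation}
In $\sum_{i\le t}\gamma_iT_i$, the coefficient of $Y_v$ is the scalar $\sum_iv_i\gamma_i$. So Lemma~\ref{lemma:forms} and \eqref{growth} give $g(t)\le h(N)+6.06\,k$. Thus $g(2^{20})-g(1)\le8.08\,k$, and there exists a power of two $u\le t/2$ such that
\begin{equation}\label{plateau}
g(2u)-g(u)\le0.404\,k.
\end{equation}

Secondly, arrange the $Y_v$ in a $w\times w$ array, with rows indexed by the first $t/2$ coordinates of $v$ and columns by the others. For $s\le t/2$ put
\[ P_s=\sum_{i=1}^s\gamma_iT_i,\qquad Q_s=\sum_{i=t/2+1}^{t/2+s}\gamma_iT_i.\]
Given the labels, $P_s$ is a function of the row sums and $Q_s$ is a function of the column sums. By \eqref{rowscolumns}, $\bI(P_s;Q_s\,|\,S)\le k/200$. Moreover, for each fixed $\gamma\in\Gamma$ the products $\gamma\gamma_i$ are again independent and uniform. Therefore
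\[ \bH(P_s\,|\,S)=\bH(Q_s\,|\,S)=g(s),\qquad \bH(P_s+\gamma Q_s\,|\,S)=g(2s).\]

Let $\nu$ be the conditional law of $P_u$ given $Q_u$, $S$ and the labels. It is a random measure. Apply Lemma~\ref{lemma:bsg} for each value of $S$ and of the labels, and then average. By \eqref{orbit} and \eqref{plateau},
\begin{equation}\label{gain}
\expect\,\bd(\Gamma\nu,\Gamma\nu)\le2\big[g(2u)-g(u)\big]+\tfrac3{200}k\le0.9\,k.
\end{equation}

Lastly, $\nu$ is typically not far from $\cY$. For all $s\le t/2$,
\[ g(2s)\ge\bH(P_s\,|\,Q_s,S)\ge g(s)-k/200.\]
Applying this for $s=1,2,4,\dots,u$ and using \eqref{gone} yields
\[ \bH(P_u\,|\,Q_u,S)\ge g(1)-k/10\ge h(1)-3k.\]
So $\expect\,\bd(\cY,\nu)\le10Nk$ by Lemma~\ref{lemma:nearby}. Together with \eqref{gain} and \eqref{orbit}, this shows that some value of $\nu$ satisfies
\[ \bd(\Gamma\nu,\Gamma\nu)+B^{-1}\bd(\cY,\Gamma\nu)\le0.95\,k.\]
Both terms are nonnegative. Hence $\cZ=\Gamma\nu$ contradicts \eqref{nodecrement}.
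\end{proof}

\section{Passage to submodules}

If $V$ is a subgroup with quotient map $\pi_V$, then $\bH(X+U_V)=\bH(\pi_VX)+\log|V|$. Consequently
\begin{equation}\label{subgroupdistance}
2\,d[X;U_V]=\bH(\pi_VX)+\big[\bH(\pi_VX)+\log|V|-\bH(X)\big].
\end{equation}
Both terms on the right are nonnegative. So each of them, and also $\big|\log|V|-\bH(X)\big|$, is at most $2\,d[X;U_V]$. The same holds for ensembles, by averaging.

\begin{proposition}\label{prop:core}
There is an absolute constant $C_0$ such that whenever $G$ is finite and \eqref{hyp} holds, for every invariant ensemble $\cY$ there exists a $\Gamma$--invariant subgroup $V$ with $\bd(\cY,U_V)\le C_0\,\bd(\cY,\cY)$.
\end{proposition}

\begin{proof}
Let $k=\bd(\cY,\cY)$. Iterating Proposition~\ref{prop:decrement} and using the triangle inequality produces invariant ensembles $\cY_n$, $n\ge1$, with
\[ k_n=\bd(\cY_n,\cY_n)\le(1-\eps)^nk,\qquad \bd(\cY,\cY_n)\le Bk/\eps.\]
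By Markov's inequality, some measure $\nu_n$ in the support of $\cY_n$ satisfies both $\bd(\nu_n,\cY_n)\le3k_n$ and $\bd(\cY,\nu_n)\le3Bk/\eps$. Since $\cY_n$ is invariant, the triangle inequality gives $d[\nu_n;\gamma\nu_n]\le6k_n$ for all $\gamma\in\Gamma$.

Because $G$ is finite, a subsequence converges to a measure $\nu$. By continuity $d[\nu;\gamma\nu]=0$ for every $\gamma$. Thus $\nu$ is uniform on a coset of a subgroup $V$ with $\gamma V=V$ for every $\gamma$, and $\bd(\cY,U_V)=\bd(\cY,\nu)\le3Bk/\eps$.
\end{proof}

A ring may have too few units for \eqref{hyp} to hold. Matrix rings always have enough; compare \cite{henriksen}.

\begin{lemma}\label{lemma:matrices}
Let $G$ be a finite $R$--module, and let $\Gamma$ be the group of automorphisms of $G\times G$ induced by $\operatorname{GL}_2(R)$. Then \eqref{hyp} holds, and every $\Gamma$--invariant subgroup equals $V\times V$ for some submodule $V\subset G$.
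\end{lemma}

\begin{proof}
Every matrix is a sum of four invertible matrices:
\[ \begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}a&1\\1&0\end{pmatrix}+\begin{pmatrix}0&-1\\-1&d\end{pmatrix}+\begin{pmatrix}1&b\\0&1\end{pmatrix}+\begin{pmatrix}-1&0\\c&-1\end{pmatrix}.\]
This gives \eqref{hyp}. It also shows that an invariant subgroup is preserved by all matrices. These include the two coordinate projections, the interchange of coordinates, and multiplication by any element of $R$.
\end{proof}

For a random variable $X$ in an $R$--module, with independent copy $X'$, set
\[ \sigma_X(\lambda)=\bH(X+\lambda X')-\bH(X),\qquad\lambda\in R.\]

\begin{theorem}\label{thm:entropy}
For every random variable $X$ in a finite $R$--module $G$,
\[ \tfrac12\max_{\lambda\in R}\sigma_X(\lambda)\le\min_V d[X;U_V]\le2C_0\max_{\lambda\in R}\sigma_X(\lambda),\]
where the minimum is taken over all submodules $V$.
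\end{theorem}

\begin{proof}
The first inequality follows from \eqref{subgroupdistance}, since $\bH(X+\lambda X')\le\log|V|+2\bH(\pi_VX)$.

For the second, let $\kappa=\max\sigma_X$, and let $\mu$ be the law of a pair $(X_1,X_2)$ of independent copies of $X$. Let $(X_1',X_2')$ be a second such pair, independent of the first, and let $\gamma=(\lambda_{ij})$ be invertible. By \eqref{KV}, each of the two variables $X_i-\lambda_{i1}X_1'-\lambda_{i2}X_2'$ has entropy at most $\bH(X)+2\kappa$. Hence $d[\mu;\gamma\mu]\le4\kappa$. Apply Proposition~\ref{prop:core} and Lemma~\ref{lemma:matrices} to the orbit $\Gamma\mu$. We obtain a submodule $V$ with
\[ 2\,d[X;U_V]=d[\mu;U_{V\times V}]=\bd(\Gamma\mu,U_{V\times V})\le4C_0\kappa.\qedhere\]
\end{proof}

\begin{lemma}\label{lemma:cover}
Let $|A+A|\le K|A|$, and let $V$ be a finite subgroup.
\begin{enumerate}
\item If some coset of $V$ contains at least $|A|/L$ points of $A$, then $A$ meets at most $KL$ cosets of $V$.
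\item If $d[U_A;U_V]\le\kappa$, then $|V|\le e^{2\kappa}|A|$, and some coset of $V$ contains at least $e^{-2\kappa}|A|$ points of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate the part of $A$ in the given coset by elements of $A$ belonging to distinct cosets. This produces disjoint subsets of $A+A$, proving (1). Statement (2) follows from \eqref{subgroupdistance}, since a variable of entropy at most $2\kappa$ takes some value with probability at least $e^{-2\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}]
Let $G_0$ be the submodule of those $x\in G$ for which $Rx$ is finite. If $x\notin G_0$ and $y\in G$, then $\{\lambda:\lambda x=y\}$ is either empty or a coset of a subgroup of infinite index in $(R,+)$. By Neumann's lemma \cite{neumann}, no group is a finite union of cosets of subgroups of infinite index. So there exists $\lambda$ such that $\lambda x\notin A-A$ for all $x\in(A-A)\setminus G_0$.

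For this $\lambda$, the sets $A+\lambda a$ are disjoint when the points $a\in A$ lie in distinct cosets of $G_0$. By \eqref{dilatehyp}, $A$ meets at most $K$ such cosets. Hence some subset of $A$ with at least $|A|/K$ elements has a translate $A_1\subset G_0$.

The set $A_1$ generates a finite module, and $|A_1+\lambda\cdot A_1|\le K^2|A_1|$ for all $\lambda$. Theorem~\ref{thm:entropy} provides a submodule $V$ with $d[U_{A_1};U_V]\le4C_0\log K$. Apply part (2) of Lemma~\ref{lemma:cover} to $A_1$, and then part (1) to $A$.
\end{proof}

The next bound is known; see \cite{bukh} for sets and \cite{GGMT2} for entropy.

\begin{lemma}\label{lemma:dilates}
$\sigma_X(2)\le3\sigma_X(1)$, and $\sigma_X(\lambda)\le(1+5\log_2\lambda)\,\sigma_X(1)$ for all integers $\lambda\ge1$.
\end{lemma}

\begin{proof}
Let $X,X',X''$ be independent copies, and write $\sigma=\sigma_X$. By data processing,
\[ \bH(X+\lambda\mu X'')\le\bH\big(X+\lambda(X'+\mu X'')\big)\le\bH(X+\lambda X')+\bI(X'';X'+\mu X'').\]
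Thus $\sigma(\lambda\mu)\le\sigma(\lambda)+\sigma(\mu)$. By \eqref{parallel},
\[ \bH\big((X+\lambda X'')+(X'+\mu X'')\big)\le\bH(X+X')+\sigma(\lambda)+\sigma(\mu).\]
Thus $\sigma(\lambda+\mu)\le\sigma(1)+\sigma(\lambda)+\sigma(\mu)$. It follows that $\sigma(2)\le3\sigma(1)$, and that $\sigma(2\lambda)$ and $\sigma(2\lambda+1)$ are at most $\sigma(\lambda)+5\sigma(1)$. Induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marton}(1)]
The set $A$ generates a finite $\integers/m\integers$--module. For $X=U_A$ we have $\sigma_X(1)\le\log K$, so $\max\sigma_X\le C\log m\log K$ by Lemma~\ref{lemma:dilates}. By Theorem~\ref{thm:entropy} and Lemma~\ref{lemma:cover}, $A$ is covered by $K^{C\log m}$ cosets of a subgroup $V$ with $|V|\le K^{C\log m}|A|$. If $|V|>|A|$, a composition series of $V$ contains a subgroup $V'$ with $|A|/m<|V'|\le|A|$. Replacing $V$ by $V'$ multiplies the number of cosets by at most $mK^{C\log m}$.
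\end{proof}

\section{Reducing the number of cosets}

Part (2) of Theorem~\ref{thm:marton} rests on an unbalanced form of Proposition~\ref{prop:core}. Put $c=1/(6C_0)$.

\begin{lemma}\label{lemma:slow}
Let $G$ be finite and assume \eqref{hyp}. If an invariant ensemble $\cY$ satisfies $h(2^j)-h(1)\le D$ for some $j\ge1$, then there exists an invariant subgroup $V$ such that
\[ \log|V|\le h(1)+CD,\qquad \bH(\pi_VY)\le C(1+c)^{-j}D.\]
\end{lemma}

\begin{proof}
Let $n=2^j$ and $h_V(b)=\bH(\pi_V(Y_1+\dots+Y_b))$. Proposition~\ref{prop:core} and \eqref{subgroupdistance} give an invariant subgroup $V_0$ with $\log|V_0|\le h(1)+2C_0D$ and $h_{V_0}(1)\le2C_0D$. By \eqref{KV}, $h_{V_0}(n)\le h_{V_0}(1)+D$. Among invariant subgroups $V\supset V_0$, choose one which minimizes $h_V(n)+\frac12\log|V|$. Then
\[ h_V(n)+\tfrac12\log|V/V_0|\le(2C_0+1)D.\]
It remains to show that $h_V(2b)\ge(1+c)h_V(b)$ for $b\le n/2$.

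Hypothesis \eqref{hyp} passes to $G/V$. Apply Proposition~\ref{prop:core} to the image of $\cY^{*b}$ in that group. We obtain an invariant subgroup $V'/V$ at distance $\kappa\le C_0[h_V(2b)-h_V(b)]$ from it. Let $s=\log|V'/V|$. By \eqref{KV} and \eqref{subgroupdistance},
\[ h_{V'}(n)+s-h_V(n)\le h_{V'}(b)+s-h_V(b)\le2\kappa.\]
The left-hand side is at least $s/2$, by the choice of $V$. So $s\le4\kappa$, and \eqref{subgroupdistance} gives $h_V(b)\le s+2\kappa\le6\kappa$. This is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marton}(2)]
We may take $G$ to be finite. Let $k=\log K$, and let $j$ be the least integer with $(1+c)^j\ge\ell^2$. Then $1\le j\le C_1\log\ell$ for an absolute constant $C_1\ge1$. Put $n=2^j$ and $\theta=\eta/C_1$, so that $(1+\theta)^j\le\ell^\eta$.

The first step is a variant of an argument of Raghavan \cite{raghavan}. Choose independent $A$--valued variables $X,X'$ which maximize
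\[ \tfrac{1+\theta}2\big[\bH(X)+\bH(X')\big]-\bH(X+X').\]
Let $W=X+X'$ and $\bar H=\frac12[\bH(X)+\bH(X')]$. Comparison with uniform variables gives
\[ \big[\bH(W)-\bar H\big]+\theta\big[\log|A|-\bar H\big]\le k.\]
Both brackets are nonnegative. In particular, $\bH(X)\ge\log|A|-2k/\theta$.

Let $W_b$ be a sum of $b$ independent copies of $W$, and let $e(b)=\bH(W_{b+1})-\bH(W_b)$. By \eqref{KV}, $e$ is nonincreasing and $e(1)\le2[\bH(W)-\bar H]\le2k$. Take further independent variables $Z,Z'$, distributed respectively as $W_b$ and as $W_b$ plus an independent copy of $X$. Given $(X+Z,X'+Z')$, the variables $X,X'$ remain independent and $A$--valued. Their maximality therefore implies
\begin{align*}
\bI\big(W;(X+Z,X'+Z')\big)&\le\tfrac{1+\theta}2\big[\bI(X;X+Z)+\bI(X';X'+Z')\big]\\
&=\tfrac{1+\theta}2\,e(b).
\end{align*}
The left-hand side is at least $\bI(W;W+Z+Z')\ge e(2b+1)$. Iterating from $b=1$ gives
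\begin{equation}\label{stam}
2^i\,e(2^i)\le k':=4\ell^\eta k\qquad\text{for }0\le i\le j.
\end{equation}
Hence $\bH(W_n)\le\bH(W)+jk'$ and $\sigma_{W_n}(1)\le k'$.

Next let $\Xi=\sum_{0\le i\le\log_2m}2^iW_n^{(i)}$, where the $W_n^{(i)}$ are independent copies of $W_n$. There are at most $\ell$ terms. By data processing, adding the $i$--th term to its predecessors increases the entropy by at most
\[ \bI\big(W_n^{(i)};W_n^{(i-1)}+2W_n^{(i)}\big)=\sigma_{W_n}(2)\le3k'.\]
Thus $\bH(\Xi)\le\bH(W)+(j+3\ell)k'$. Expand any $\lambda\in[0,m)$ in binary. Then \eqref{parallel} and \eqref{stam} give $\bH(\Xi+\lambda W)-\bH(\Xi)\le\ell\,e(n)\le\ell k'/n$. By \eqref{KV}, every integer linear form in $2n$ independent copies of $W$ therefore has entropy at most
\[ \bH(\Xi)+2\ell k'\le\bH(W)+C\ell^{1+\eta}k.\]

Let $\Gamma$ be as in Lemma~\ref{lemma:matrices} with $R=\integers/m\integers$, and let $\cY$ be the orbit of the law of a pair of independent copies of $W$. Each coordinate of $Y_1+\dots+Y_n$ is a form of the kind just considered, and $h(1)=2\bH(W)$. So Lemma~\ref{lemma:slow} applies with $D=C\ell^{1+\eta}k$. It gives a subgroup $V\times V$ with
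\[ \log|V|\le\log|A|+C\ell^{1+\eta}k,\qquad \bH(\pi_VX)\le\bH(\pi_VW)\le Ck.\]
Thus $\bH(X\,|\,\pi_VX)\ge\log|A|-Ck/\eta$, and some coset of $V$ contains at least $K^{-C/\eta}|A|$ points of $A$. Lemma~\ref{lemma:cover} completes the proof.
\end{proof}

\section{Extension to functions}

We use the Balog--Szemer\'edi--Gowers theorem in the following form \cite{taovu}. Let $L\ge2$, and suppose that $a+b=a'+b'$ has at least $|E|^3/L$ solutions in a finite subset $E$ of an Abelian group. Then some $A\subset E$ satisfies $|A|\ge L^{-C}|E|$ and $|A+A|\le L^C|A|$.

\begin{proof}[Proof of Theorem~\ref{thm:young}]
We may assume that $f_j\ge0$ and $\norm{f_j}_{p_j}=1$. Characters of $G$ take values in the $m$--th roots of unity, so $G$ is totally disconnected and has arbitrarily small compact open subgroups. Since $mG=0$, every compact set lies in a compact open subgroup. Hence the $f_j$ can be approximated in norm by functions on a finite quotient of a compact open subgroup. Up to constant factors, the hypothesis and conclusion are stable under sufficiently small perturbations, by \eqref{young} and H\"older's inequality. Neither depends on the normalization of Haar measure. So we may take $G$ to be finite, with counting measure.

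Let $E_{j,i}=\{2^i\le f_j<2^{i+1}\}$ and $a_{j,i}=2^i|E_{j,i}|^{1/p_j}$, discarding empty sets. Then $\sum_ia_{j,i}^{p_j}\le1$. For sets $E_1,E_2,E_3$ write
\[ T(E_1,E_2,E_3)=\langle\one_{E_1}*\one_{E_2},\one_{E_3}\rangle=\tau\prod_j|E_j|^{1/p_j}.\]
Since $T\le\prod_j|E_j|/\max_j|E_j|$, we have $\tau\le(\min_j|E_j|/\max_j|E_j|)^\rho$, where $\rho=\min_j(1-1/p_j)$. To each triple of level sets attach the weight $\omega=\tau\prod_ja_{j,i_j}$. By hypothesis, $8\sum\omega\ge\delta$.

We claim that $\sum\omega^{1/2}\le C$. For fixed $j$ and $s$, the numbers $a_{j,i}$ with $2^s\le|E_{j,i}|<2^{s+1}$ are comparable to distinct terms of a geometric sequence. So the sum of their square roots is at most $C\alpha_{j,s}^{1/2}$, where $\alpha_{j,s}$ is the largest of them, or zero if there are none. Therefore
\[ \sum\omega^{1/2}\le C\sum_{s_1,s_2,s_3}2^{-\rho(|s_1-s_2|+|s_1-s_3|)/4}\prod_j\alpha_{j,s_j}^{1/2}.\]
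The claim follows from H\"older's inequality with exponents $2p_j$.

Consequently some triple $E_1,E_2,E_3$ of level sets has $\omega\ge\delta^C$. All four factors of $\omega$ are at most $1$. With $n=\max_j|E_j|$, it follows that
\[ T(E_1,E_2,E_3)\ge\delta^Cn^2,\qquad f_j\ge\delta^Cn^{-1/p_j}\text{ on }E_j.\]
Let $E$ consist of those $x\in E_1$ which contribute at least $T(E_1,E_2,E_3)/2n$ to $T$. Then $T(E,E_2,E_3)\ge\delta^Cn^2$ and $|E|\ge\delta^Cn$. Two applications of the Cauchy--Schwarz inequality show that $a+b=a'+b'$ has at least $T(E,E_2,E_3)^4/n^5\ge\delta^Cn^3$ solutions in $E$.

By the Balog--Szemer\'edi--Gowers theorem and Theorem~\ref{thm:marton}(1), there exist a subgroup $V$ with $|V|\le n$ and a point $x_1$ such that $E'=E\cap(x_1+V)$ has at least $\delta^{C\log m}n$ elements. By the definition of $E$, $T(E',E_2,E_3)\ge\delta^{C\log m}n^2$.

For each coset $y+V$ put $b_y=|E_2\cap(y+V)|\,|E_3\cap(x_1+y+V)|$. Summing over cosets gives $\sum b_y\ge T(E',E_2,E_3)$ and $\sum b_y^{1/2}\le n$. So $b_{x_2}\ge\delta^{C\log m}n^2$ for some $x_2$. Thus $|E_j\cap(x_j+V)|\ge\delta^{C\log m}n$ for $j=1,2,3$. Since $|V|\le n$, \eqref{youngconclusion} follows.
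\end{proof}

The same results solve Cauchy's functional equation approximately. In contrast with the Euclidean result of \cite{christyoung}, the equation may here fail for most pairs.

\begin{corollary}
Let $\varphi:E\to E'$ be a map between finite-dimensional vector spaces over a finite field $\mathbb F$.
\begin{enumerate}
\item If for each $\lambda\in\mathbb F$ the expression $\varphi(x)+\lambda\varphi(y)-\varphi(x+\lambda y)$ takes at most $K$ values, then $\varphi-L$ takes at most $K^C$ values for some $\mathbb F$--linear map $L$.
\item If $|\mathbb F|=p$ is prime and $\varphi(x)+\varphi(y)=\varphi(x+y)$ for at least $\delta|E|^2$ pairs, where $0<\delta\le\frac12$, then $\varphi$ agrees with an affine map at $\delta^{C\log p}|E|$ or more points.
\end{enumerate}
\end{corollary}

\begin{proof}
Given a subspace $V\subset E\times E'$ with projection $V_1\subset E$, choose a linear map $L$ whose graph over $V_1$ lies in $V$. On any coset of $V$, the function $(x,z)\mapsto z-Lx$ takes $|V|/|V_1|$ values.

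In case (1), the graph of $\varphi$ satisfies \eqref{dilatehyp}. It is therefore covered by $K^C$ cosets of a subspace with $|V|\le K^C|E|$. This forces $|V_1|\ge K^{-C}|E|$, and (1) follows.

In case (2), the Cauchy--Schwarz inequality shows that the Balog--Szemer\'edi--Gowers theorem applies to the graph. By Theorem~\ref{thm:marton}(1), some coset of a subspace with $|V|\le|E|$ contains at least $\delta'|E|$ points of the graph, where $\delta'=\delta^{C\log p}$. Then $|V|/|V_1|\le1/\delta'$, so $\varphi-L$ is constant on a set of at least $\delta'^2|E|$ points.
\end{proof}

We conclude with the standard example of a Euclidean box, which shows that the logarithm is necessary.

\begin{proposition}\label{prop:sharp}
Let $m\ge2$, $n\ge1$ and $K=2^n$. There exists $A\subset(\integers/m\integers)^n$ with $|A+A|\le K|A|$ such that any covering of $A$ by $M$ cosets of a subgroup $V$ satisfies
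\[ M\,\big(|V|/|A|\big)^{1/2}\ge K^{\frac14\log_2m-4}.\]
Moreover, $\log m$ cannot be replaced by $o(\log m)$ in Theorem~\ref{thm:young}.
\end{proposition}

\begin{proof}
Let $b=\lfloor\sqrt m\rfloor$, $I=\{0,\dots,b-1\}$ and $A=I^n$. Then $|A+A|\le2^n|A|$. Fix $p\in(1,\infty)$ and put $\beta=8\,b^{-\min(1/p,\,1-1/p)}$. We claim that for every subgroup $V$ and every $x$,
\begin{equation}\label{box}
|A\cap(x+V)|\le\beta^n|A|^{1/p}|V|^{1-1/p}.
\end{equation}
For $n=1$ and $|V|=s$, the left-hand side is at most $\lceil bs/m\rceil\le2\max(1,s/b)$. This gives \eqref{box}, since $1\le s\le m\le4b^2$. The general case follows by induction. Indeed, project $V$ to the first coordinate, and apply the bound to the image and to the cosets of the kernel.

For $p=2$ we have $\beta\le16\,m^{-1/4}$, which gives the first assertion. For the second, take $f_1=f_2=\one_A$ and $f_3=\one_{A+A}$. The hypothesis of Theorem~\ref{thm:young} holds with $\delta=2^{-n}$. By \eqref{box} with $p=p_1$, the factor $\delta^{C\log m}$ in \eqref{youngconclusion} cannot be replaced by anything larger than $\delta^{\log_2(1/\beta)}$. This exponent is comparable to $\log m$ for large $m$.
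\end{proof}

\end{document}
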